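\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{adden}[prop]{Addendum}
\newtheorem{quess}[prop]{Questions}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\Q{{\mathbb Q}}
\def\W{{\mathcal W}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\L{{\mathcal L}}
\def\Rad{{\mathcal R}}
\def\Triv{{\mathcal T}}

\begin{document}
\title{Engel structures without closed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Engel structure on a closed 4-manifold is homotopic, through Engel structures, to one whose characteristic line field has no closed orbit. Thus, the Engel analogue of the Seifert and Weinstein conjectures fails on every closed parallelizable 4-manifold, in every homotopy class. In fact, any finite list of free homotopy classes of loops occurs as the complete list of closed characteristics. The proof constructs an Engel plug, which is inserted along Legendrian tori. These tori are produced by adapting the zig-zag method that Gompf used to find transverse tori.
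\end{abstract}
\maketitle

\section{Introduction}

An Engel structure is a plane field $\D$ on a 4-manifold $M$ such that $\E=[\D,\D]$ has rank 3 and $[\E,\E]=TM$. It comes with a dynamical system, the {\em characteristic line field} $\W\subset\D$ defined by $[\W,\E]\subset\E$. The orbits of $\W$ are called {\em characteristics}. It is natural to ask Seifert's question about them: must some orbit close up? For smooth flows on 3-manifolds the answer is no \cite{Ku}, whereas for Reeb flows on closed 3-manifolds it is yes \cite{T}. This article answers the question for each homotopy class of Engel structures on each closed manifold. The closed characteristics can always be removed.

\subsection{Background}
Every closed parallelizable 4-manifold has an Engel structure, by Vogel \cite{V}. Casals, P\'erez, del Pino and Presas \cite{CPPP} showed that every formal Engel structure is homotopic to a genuine one, and there are classification theorems for the loose \cite{CPP} and overtwisted \cite{PV} structures. These results do not determine whether $\W$ must have closed orbits.

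Closed characteristics are the exceptional objects in the theory of curves tangent to $\D$. Bryant and Hsu \cite{BH} proved that short characteristic arcs are rigid among such curves. Del Pino and Presas \cite{PP} proved the h-principle for immersed tangent loops once the closed characteristics are excluded, and showed that it can fail otherwise. Closed characteristics also obstruct the realization of a given $\E$ by an Engel structure \cite{KV}, \cite{Pi}.

Some Engel structures without closed characteristics can be obtained on special manifolds, for example by suspending a contactomorphism with no periodic points; see \cite{PP} and \cite{Mi} for constructions in which $\W$ is explicit. To our knowledge, no method was available for a general manifold or a given homotopy class.

The usual tool for such problems is a {\em plug}, introduced by Wilson \cite{Wi} and adapted to Hamiltonian flows by Ginzburg \cite{Gi}. A plug traps some of the orbits entering a flow box, and releases the others at their original exit points. The second property is normally achieved by following half of the plug with its mirror image. In an Engel manifold, however, $\D$ must turn inside $\E$ in a fixed direction as one moves along $\W$. Reflection reverses that direction. In addition, a thin flow box allows very little total turning.

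\subsection{Results}

\begin{thm}\label{main}
Every Engel structure on a closed 4-manifold is homotopic, through Engel structures, to one with no closed characteristics.
\end{thm}

\noindent All structures here are $C^\infty$. The homotopy cannot in general be $C^\infty$-small, since hyperbolic closed characteristics survive small perturbations. Combining the theorem with the existence results quoted above gives:

\begin{cor}
Every closed parallelizable 4-manifold admits an Engel structure with no closed characteristics. There is one in each homotopy class of formal Engel structures. \qed
\end{cor}

The theorem of \cite{PP} says that the space of immersed loops tangent to $\D$, but not everywhere tangent to $\W$, is weakly homotopy equivalent to the space of loops in $M$ equipped with a nowhere-zero section of $\D$. For the structures of Theorem~\ref{main}, this h-principle therefore holds for all immersed tangent loops.

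We can also prescribe the closed characteristics.

\begin{thm}\label{prescribe}
Let $c_1,\dots,c_n$ be free homotopy classes of unoriented loops in a closed Engel manifold, with repetitions and trivial classes allowed. Then the Engel structure is homotopic, through Engel structures, to one with exactly $n$ closed characteristics. These are hyperbolic and represent $c_1,\dots,c_n$.
\end{thm}

Both theorems follow from a relative statement. Call a compact union $K$ of characteristics {\em isolated} if it has a compact neighborhood containing no other complete characteristic. Theorem~\ref{main} is the case $K=\emptyset$ of the following:

\begin{thm}\label{relative}
Let $K$ be an isolated union of characteristics in a closed Engel manifold. Then there is a homotopy through Engel structures, fixed near $K$, after which every closed characteristic lies in $K$.
\end{thm}

The proof has two parts. The first is an Engel plug with torus symmetry, whose halves are not mirror images. They twist the passing orbits by unbounded amounts of opposite sign, and we arrange the singularities of the two twists to cancel exactly.

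The plug has to be inserted along a family of tori that are Legendrian in the sense of Gompf \cite[Definition~3.1]{Go} and nowhere tangent to $\W$. The second part of the proof supplies these, using the main idea of \cite{Go}. There, one draws an {\em immersed} surface in the local orbit space of $\W$, and separates its sheets in the $\W$-direction. The surface is made to follow $\D$ by zig-zags with many small teeth, so that the operation is $C^0$-small; see \cite[Lemmas~2.3 and 3.8, Theorem~3.11]{Go}. Gompf's teeth end in cusps, which lift to $\W$-tangencies. We instead deform the Engel structure near each tooth, so that the tooth can be rounded. The smallness of the teeth then guarantees that these deformations hardly move the characteristics, so that none of them can evade the plugs. Our tori are products of a transverse circle with a profile curve, as in del Pino and Vogel \cite{PV}, whose Engel--Lutz twist is an earlier modification of Engel structures along tori.

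\subsection{Future directions}
Our plug contains attracting tori, and it is built with cutoff functions. The intermediate structures in our homotopies may have closed characteristics. The following questions are not addressed here.

\begin{quess}
a) Can the structure in Theorem~\ref{main} be chosen real analytic? Can its characteristic flow preserve a volume form?

b) If two Engel structures without closed characteristics are homotopic, are they homotopic through such structures?
\end{quess}

\subsection{Organization and conventions}
Section~\ref{Back} sets up local models. Section~\ref{Plug} builds the plug, and Section~\ref{Room} builds the tori; the two constructions are independent. The theorems are proved in Section~\ref{Proofs}. Manifolds and Engel flags are assumed oriented. A closed characteristic is {\em hyperbolic} if its linearized return map has no eigenvalue of modulus 1. A finite union of such characteristics is isolated.

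\section{Further background}\label{Back}

\subsection{Defining forms and the standard model}
Let $\alpha,\beta$ be pointwise independent 1-forms on a 4-manifold, and let $\D=\ker\alpha\cap\ker\beta$. If
\begin{equation}\label{crit}
d\alpha|\D=0,\qquad d\beta|\D\ne0,\qquad \alpha\wedge d\alpha\ne0
\end{equation}
at every point, then $\D$ is Engel, with $\E=\ker\alpha$ and $\W=\ker(d\alpha|\E)$. The {\em standard model} is $\R^4$ with
$$\alpha_0=dz-y\,dx,\qquad \beta_0=dy-w\,dx,$$
so that $\W$ is spanned by $\partial_w$. It has automorphisms
\begin{align*}
S_{a,c}(x,y,z,w)&=(ax,\ acy,\ a^2cz,\ cw),\qquad a,c>0,\\
T_{x_0,y_0,w_0}(x,y,z,w)&=(x+x_0,\ y+y_0+w_0x,\ z+y_0x+\tfrac12w_0x^2,\ w+w_0).
\end{align*}
The model is the space of 2-jets of graphs $z(x)$. Hence any $g\in{\rm GL}(2,\R)$, acting on the $xz$-plane, induces an Engel isomorphism defined wherever the image of the tangent line is not vertical. The maps $S_{a,c}$ and $T_{0,y_0,0}$ arise in this way.

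\subsection{Transverse hypersurfaces}\label{Develop}
A hypersurface $N$ transverse to $\W$ carries the contact structure $\xi=\E\cap TN$ and the line field $\L=\D\cap TN$. Flowing along $\W$ preserves $\xi$. Any diffeomorphism between such hypersurfaces that preserves $(\xi,\L)$ extends to an Engel isomorphism of neighborhoods; see \cite{Mo} or \cite[Section~2.3.2]{Go}.

A {\em model solid torus} is a compact $\W$-transverse hypersurface with a neighborhood identified with a neighborhood of
$$\{|x|\le5r,\ |y|\le 5r,\ w=0\}$$
in the standard model mod unit $z$-translation, for some $r>0$. Its {\em inner part} is the subset $|x|,|y|<r$.

Every knot in $N$ transverse to $\xi$ is the core of a model solid torus in $N$. To see this, choose an annulus transverse to $\L$ containing the knot. Give it coordinates $(y,z')\in(-\epsilon,\epsilon)\times\R/\Z$ so that the knot is $y=0$ and $\partial_y\in\xi$ there. Extend $y,z'$ to be constant along $\L$. Then $\xi=\ker(dz'+x\,dy)$ for a function $x$ vanishing on the knot, and the contact condition says that $(x,y,z')$ are coordinates. With $z=z'+xy$ we have $\xi=\ker\alpha_0$ and $\L=\xi\cap\ker dy$, as required. Note that these coordinates vary smoothly under small changes of $\L$.

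\begin{lem}\label{cover}
Let $Z$ and $K$ be disjoint compact sets in an Engel manifold. There are finitely many disjoint model solid tori, disjoint from $K$, whose inner parts meet every characteristic through $Z$.
\end{lem}

\begin{proof}
Cover $Z$ by finitely many compact flow boxes $D^3\times[-1,1]$ that avoid $K$, and treat these in turn. Each segment $\{P\}\times[-1,1]$ meets the previously chosen solid tori in a finite set. Thus, there are a neighborhood $U_P$ of $P$ (in a slightly enlarged ball) and an interval $I_P$ such that $U_P\times I_P$ avoids them and $K$. Choose a transverse knot in $U_P$ through $P$. After shrinking $I_P$, we obtain a model solid torus in $U_P\times\{t\}$ for each $t\in I_P$, whose inner part projects over a neighborhood of $P$ independent of $t$. Finitely many of these neighborhoods cover $D^3$. Use the corresponding solid tori at distinct heights $t$.
\end{proof}

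\section{Building the plug}\label{Plug}

For a lattice $\Gamma$ in the $xz$-plane, $y_0\in\R$ and $r,\delta>0$, consider the box
$$\Pi=(\R^2/\Gamma)\times\{|y-y_0|\le r,\ |w|\le\delta\}$$
with the standard Engel structure.

\begin{prop}\label{plug}
The standard structure on $\Pi$ is homotopic, through Engel structures that are standard near $\partial\Pi$, to one with these properties:
\begin{itemize}
\item[a)] There is no closed characteristic in $\Pi$.
\item[b)] If a characteristic runs from $w=-\delta$ to $w=\delta$, then its endpoints have the same coordinates $(x,y,z)$, and these satisfy $|y-y_0|>r/10$.
\end{itemize}
\end{prop}

We will need a variant for Theorem~\ref{prescribe}.

\begin{adden}\label{create}
If $\Gamma=\Z\times\ell\Z$, there is also such a homotopy after which some circle parallel to the $z$-axis is a closed characteristic.
\end{adden}

\subsection{Invariant structures}\label{Invariant}
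Write $\theta=(x,z)$. We work with Engel structures on $\R^2\times\R^2$ that are invariant under all translations of the second factor, whose coordinate is $\theta$. An invariant vector field spanning $\W$ projects to a {\em planar field} on the first factor. Over a zero of the planar field, the characteristics are parallel straight lines. A {\em modification} of an invariant structure is another one that agrees with it outside a compact subset of the first factor. It is {\em inessential} in an open subset of that factor if it is joined to the original by a path of modifications supported in a fixed compact part of the subset.

Let
$$C(h)=(\cos h,\sin h),\qquad R(h)=(-\sin h,\cos h),$$
so $C'=R$ and $R'=-C$. Suppose that over some planar region $\D=\ker\omega$, where $\omega=d\theta+B$ for an $\R^2$-valued 1-form $B$ on the region, and
\begin{equation}\label{radial}
dB=-C(h)\rho
\end{equation}
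for a submersion $h$ and an area form $\rho$. We then call $\D$ {\em radial}, with {\em label} $h$. The forms $\alpha=\langle R(h),\omega\rangle$ and $\beta=\langle C(h),\omega\rangle$ satisfy
$$d\alpha=-dh\wedge\beta,\qquad d\beta=dh\wedge\alpha-\rho.$$
By \eqref{crit}, a radial plane field is Engel, and its planar orbits are level curves of $h$.

The {\em radial model} $\Rad$ is given over the $hm$-plane by
$$\omega=d\theta+B_0,\qquad B_0=mC(h)\,dh.$$
Here $\rho=dh\wedge dm$ and $\W$ is spanned by $\partial_m$. If a radial structure over a rectangle has coordinates $(h,m)$ with $\rho=dh\wedge dm$, then $B-B_0$ is exact. A change of variables $\theta\mapsto\theta+S(h,m)$ therefore identifies the structure with $\Rad$.

In a modification of $\Rad$, consider a family of planar orbits that pass from $m=-\infty$ to $m=\infty$, each having the same label $h$ at both ends. The characteristics over them send $\theta$ to $\theta+\Delta(h)$, for some {\em displacement} $\Delta$. This map preserves the contact structure $\ker\langle R(h),d\theta\rangle$, so
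$$\Delta'(h)=\tau(h)C(h).$$
We call the function $\tau$ the {\em twist}.

\subsection{Trapping with positive twist}
Our first ingredient is a {\em dipole}. Its planar field has a sink, a source and two saddles.

\begin{lem}\label{dipole}
Let $h_+-h_-=3\pi/2$ and $\kappa,\eta>0$. There is a modification of $\Rad$, inessential in the strip $h_--\eta<h<h_++\eta$, such that:
\begin{itemize}
\item[a)] The planar field has four zeros and no periodic orbits.
\item[b)] The planar orbit coming from $m=-\infty$ with label $h$ reaches $m=\infty$ if and only if $h\notin[h_-,h_+]$. It then leaves with the same label.
\item[c)] The function $\tau(h)-\kappa/|h-h_+|$ extends smoothly to $[h_+,\infty)$, and $\tau(h)-\kappa/|h-h_-|$ extends smoothly to $(-\infty,h_-]$.
\end{itemize}
\end{lem}

\begin{proof}
For $t\in[-1,1]$, put $a=p^2+v^2-t$ on the $pv$-plane. Let $\D_t$ be spanned by $\partial_p$ and $X=\partial_x+p\partial_z+a\partial_v$. We have
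$$Z=[\partial_p,X]=\partial_z+2p\partial_v,\qquad [\partial_p,Z]=2\partial_v,\qquad [X,Z]=-4pv\partial_v.$$
Thus, $\D_t$ is Engel, and $\W$ is spanned by $X+2pv\partial_p$. Along a characteristic,
\begin{equation}\label{flow}
\dot p=2pv,\qquad \dot v=a,\qquad \dot x=1.
\end{equation}
The vector $F=(F_1,F_2)=(v^2-p^2-t,\,2p)$ satisfies $\dot F=2vF$, so its argument $\phi$ is constant along orbits. Where $a>0$, we have $\D_t=\ker(d\theta+B)$ with $B=-(1,p)\,dv/a$, and
$$dB=-(-F_2,F_1)\,\frac{dp\wedge dv}{a^2},\qquad \frac{\partial\phi}{\partial p}=\frac{2a}{|F|^2}>0.$$
Hence $\D_t$ is radial there, with label $h=\phi+\pi/2$.

Choose $\phi_0$ with $3\pi/4<\phi_0<\min(\pi,3\pi/4+\eta)$, and let $k=-\cot\phi_0>1$. The region
$$Q_t=\{|v|\le2,\ |p|\le k+\sqrt{k^2-t+v^2}\}$$
contains the set $a\le0$ in its interior. Its two sides are orbit segments on which $\phi=\pm\phi_0$. The functions $(h,m)=(\phi+\pi/2,v)$ identify a collar of $\partial Q_t$ with a collar of the boundary of the rectangle $Q=\{|h-\pi/2|\le\phi_0,\ |m|\le2\}$. For $t=-1$ they define a diffeomorphism $Q_{-1}\to Q$. By isotopy extension, the collar maps extend to a smooth family of diffeomorphisms $Q_t\to Q$ beginning with this one. Use them to transfer $\D_t$ to $Q$.

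Next we extend these structures radially outside $Q$, with $h$ the first coordinate. Extend the area forms $\rho_t$ from the collar to positive forms that agree with $dh\wedge dm$ outside a compact subset of the strip $|h-\pi/2|<3\pi/4+\eta$. We need to extend the forms $B_t$ to solutions of \eqref{radial} that equal $B_0$ outside a compact subset of the strip. This is possible exactly when
$$\int_{\R^2-Q}C(h)\,(\rho_t-dh\wedge dm)=\int_{\partial Q}(B_t-B_0).$$
The vectors $C(h)$ for $h-\pi/2=0,\pm2\pi/3$ positively span $\R^2$. We can therefore arrange this equation, smoothly in $t$, by adding nonnegative multiples of three bump forms to $\rho_t$, supported above $Q$ near these labels.

We now have a path of modifications of $\Rad$. The one with $t=-1$ is radial everywhere, with the same label function as $\Rad$. Linear interpolation of the forms $B$ joins it to $\Rad$ through radial structures. Thus, the modification with $t=1$ is inessential.

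For $t=1$, the functions $\zeta_\pm=v\pm p$ separate \eqref{flow} into the two equations $\dot\zeta_\pm=\zeta_\pm^2-1$. This proves (a). Consider the orbit entering $Q_1$ at $(p,-2)$. If $|p|\le3$, or equivalently $|\phi|\le3\pi/4$, then both $\zeta_\pm$ converge and $v$ remains nonpositive, so the orbit never leaves. Otherwise, one of $\zeta_\pm$ increases from $|p|-2>1$ until the orbit exits. Since $\phi$ is preserved, it exits at $(p,2)$. This proves (b) with $h_\pm=\pi/2\pm3\pi/4$.

The change in $x$ across $Q_1$ is the transit time
$$\int_{|p|-2}^{|p|+2}\frac{d\zeta}{\zeta^2-1}=\frac12\log\frac{p^2-1}{p^2-9}.$$
The contribution from outside $Q$ is smooth in $h$. Hence near $h_\pm$, the $x$-component of $\Delta$ is $-\frac12\log|h-h_\pm|$ plus a smooth function. Its derivative is $\tau(h)\cos h$, and $\cos h_\pm=\mp1/\sqrt2$. This gives (c) with $\kappa=1/\sqrt2$.

Finally, rotating the $\theta$-plane translates all labels, and the automorphism $(h,m,\theta)\mapsto(h,sm,s\theta)$ of $\Rad$ multiplies the twist by any $s>0$.
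\end{proof}

Two difficulties remain. The twist must be cancelled, and a dipole requires an interval of labels of length more than $3\pi/2$, whereas only a short one is available in $\Pi$. The next construction handles both.

\subsection{Islands with negative twist}\label{Islands}
Let $H(u,q)$ be a smooth function that is even in $q$, so that $f=-H_q/q$ is smooth. Let $\nu=n\,du\wedge dq$ be a 2-form with $q^2n<1$. Choose an $\R^2$-valued 1-form $A$ on the $uq$-plane with
\begin{equation}\label{dA}
dA=fR(H)\,du\wedge dq+C(H)\,\nu,
\end{equation}
and set
$$\alpha=\langle R(H),d\theta+A\rangle,\qquad \gamma=\langle C(H),d\theta+A\rangle,\qquad \beta=du-q\gamma.$$

\begin{lem}\label{Hform}
If $f\ne0$ at each critical point of $H$, then $\D=\ker\alpha\cap\ker\beta$ is Engel. Its characteristics are given by
\begin{equation}\label{Hflow}
\dot u=-H_q,\qquad \dot q=H_u,\qquad \dot\theta=fC(H)-A(\dot u,\dot q).
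\end{equation}
Where $q\ne0$, it is radial with label $H$ and $\rho=q^{-2}du\wedge dq-\nu$.
\end{lem}

\begin{proof}
We have $d\alpha=-dH\wedge\gamma+f\,du\wedge dq$ and $d\gamma=dH\wedge\alpha+\nu$. Let $(e_u,e_q,e_\gamma,e_\alpha)$ be dual to $(du,dq,\gamma,\alpha)$. Then $\D$ is spanned by $e_q$ and $X=e_\gamma+qe_u$, and
$$d\alpha(e_q,X)=-H_q-qf=0,\qquad d\beta(e_q,X)=-1+q^2n\ne0.$$
Since $dH$ and $f$ have no common zero, \eqref{crit} holds. The kernel of $d\alpha|\E$ is spanned by $-H_qe_u+H_ue_q+fe_\gamma$, giving \eqref{Hflow}. For $q\ne0$, $\D$ is the kernel of $d\theta+A-C(H)\,du/q$, whose exterior derivative is $-C(H)\rho$. Also $dH\ne0$ there, since $H_q=-qf$.
\end{proof}

Let $\Triv$ denote the structure with $H=u$, $\nu=0$ and $A=0$. Over $|u|<\pi/2$ it is the standard model, by the substitution
\begin{equation}\label{subst}
y=\tan u,\qquad w=q/\cos^3u.
\end{equation}
Displacement and twist are defined for modifications of $\Triv$ just as for $\Rad$.

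Choose an odd smooth function $G(u)$ whose restriction to $u\ge0$ is positive on $(\frac14,\frac12)$ and vanishes elsewhere. We require $u+G(u)$ to have exactly two critical points with $u>0$, both nondegenerate: a local maximum with value $9\pi/2$, followed by a local minimum at some point $u_0$. The value $b$ of this minimum lies in $(\frac14,\frac12)$. Choose an even function $\chi(q)$ supported in $[-1,1]$, with $\chi(0)=1$, $\chi''(0)<0$, and $\chi'<0$ on $(0,1)$. The functions
$$u+s\chi(q)G(u),\qquad 0\le s\le1,$$
satisfy the hypothesis of Lemma~\ref{Hform}. Indeed, at a critical point we have $s\chi G'=-1$. This forces $G\ne0$, then $q=0$, and so $f=-s\chi''(0)G\ne0$.

For $s=1$ there are two extrema and two saddles. Replace this function by its quadratic Taylor polynomial near each saddle, using a cutoff that keeps it odd in $u$ and even in $q$. The change can be made $C^2$-small, so it creates no critical points and preserves the sign of $f$ near the saddles. Call the result $H$. We now have a smooth path $H_s$ from $H_0=u$ to $H_1=H$, satisfying the hypothesis of Lemma~\ref{Hform}, with $H_s=u$ outside $[-\frac12,\frac12]\times[-1,1]$.

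The planar flow of $H$ is as follows. The saddles $(\pm u_0,0)$ have labels $\pm b$. Each has a homoclinic loop bounding a closed disk, which we call an {\em island}. The right island is filled by periodic orbits whose labels increase from $b$ to $9\pi/2$ at the center, and the left island is symmetric. For each label $h$, exactly one orbit comes from $q=-\infty$. If $h=\pm b$ it converges to a saddle. Otherwise it crosses the $u$-axis once and continues to $q=\infty$. These orbits pass between the islands when $|h|<b$, and outside them when $|h|>b$.

For $|h|>b$, let $T(h)=\int f\,dt$ along the orbit from $q=-\infty$. This is an odd function that vanishes for $|h|\ge\frac12$. Near the right saddle,
$$H=b+\tfrac12\bigl(k_1(u-u_0)^2-k_2q^2\bigr),\qquad f=k_2,$$
with $k_1,k_2>0$. Put $\kappa=\sqrt{k_2/k_1}$. An orbit with $h$ slightly larger than $b$ passes this saddle once. For small fixed $q_0$, its portion with $|q|\le q_0$ contributes
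$$2\kappa\,{\rm arsinh}\Bigl(q_0\sqrt{k_2/(2(h-b))}\Bigr)$$
to $T(h)$, and the rest contributes a smooth function. Hence $T(h)+\kappa\log(h-b)$ extends smoothly to $h=b$. By symmetry,
\begin{equation}\label{negative}
T'(h)+\frac{\kappa}{|h|-b}\quad\text{extends smoothly to }\{|h|\ge b\}.
\end{equation}

\subsection{Matching the ends}\label{Match}
We first locate copies of $\Rad$ that are infinitely long in the $m$-direction. Along any forward planar orbit of $H_s$ in the half-plane $q<0$, the integral $\int dt/q^2$ diverges before the orbit leaves the half-plane. Indeed, either the orbit reaches the axis at a time $t_0$, with $|q|=O(|t-t_0|)$, or it eventually stays in $-1\le q<0$ forever.

Call the part of an orbit from $q=-\infty$ that precedes the axis an {\em incoming arc}. On these arcs, define $m=\int_{-\infty}^t dt/q^2$. Then $(H_s,m)$ identifies their union with $\R\times(0,\infty)$, smoothly in $s$, and $q^{-2}du\wedge dq=dH_s\wedge dm$.

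Take two dipoles from Lemma~\ref{dipole}, using $\eta=\frac14$ and the constant $\kappa$ of \eqref{negative}. Their trapped intervals are to be
$$I_+=[b-3\pi/2,\ b],\qquad I_-=[-b,\ -b+3\pi/2].$$
Denote their twists by $\tau_+$ and $\tau_-$, and define
\begin{equation}\label{mu}
\mu(h)=T'(h)+\tau_+(h)\ \text{ for }h>b,\qquad \mu(h)=T'(h)+\tau_-(h)\ \text{ for }h<-b.
\end{equation}
By \eqref{negative} and Lemma~\ref{dipole}(c), the poles cancel. Thus, $\mu$ extends to a smooth function with compact support in $(-1,1)$.

The vectors $C(h)$ with $|h|<b$ span $\R^2$. Using two bump functions in that interval, we can choose the extension $\mu$, and a smooth path $\mu_s$ from $0$ to $\mu$ supported in a compact subset of $(-1,1)$, so that
\begin{equation}\label{moment}
\int\mu_s(h)C(h)\,dh=-\int f_sR(H_s)\,du\wedge dq.
\end{equation}
Choose $m_1$ large and a function $\psi\ge0$ supported in $(1,m_1)$, with integral 1 and $\sup|\mu_s|\cdot\sup\psi<1$ for all $s$. On the incoming arcs let
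$$\nu_s=\mu_s(H_s)\psi(m)\,dH_s\wedge dm,$$
and extend by zero. These forms satisfy the inequality $q^2n<1$. By \eqref{moment}, the right side of \eqref{dA} has integral zero. It therefore has primitives $A_s$ with compact support in the strip $|u|<1$, smooth in $s$, with $A_0=0$. Lemma~\ref{Hform} gives a modification of $\Triv$ for $s=1$ that is inessential in this strip.

We compute its twist for $|h|>b$. By \eqref{Hflow}, $\Delta(h)=T(h)C(h)-\int A_1$, where the integral is along the orbit with label $h$. Since $du\wedge dq=dH\wedge dt$, Stokes' Theorem and \eqref{dA} show that the derivative of this integral with respect to $h$ is $T(h)R(h)+\mu(h)C(h)$. Therefore
\begin{equation}\label{twist}
\Delta'(h)=\bigl(T'(h)-\mu(h)\bigr)C(h).
\end{equation}

Now we insert the dipoles, using the islands to supply the extra labels. Let $U_+$ consist of the incoming arcs with label greater than $-b$, together with the part of the left island where $q<0$. This set is open, and $H\colon U_+\to(-9\pi/2,\infty)$ is a surjective submersion whose fibers are single orbit arcs. (The fiber over $-b$ is the lower half of the homoclinic loop.) The same is true after deleting the portions $m\le m_1$ of the incoming arcs, which contain the support of $\nu_1$.

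Since the fibers are contractible, what remains has a section over the closed $\frac14$-neighborhood $J$ of $I_+$. Flow this section forward, using $\int dt/q^2$ as the second coordinate. By Section~\ref{Invariant}, we obtain a copy of $\Rad$ over $J\times[0,\infty)$. Insert the first dipole there, after translating it in the $m$-direction. Similarly, insert the second dipole into the image of $U_+$ under $(u,q)\mapsto(-u,-q)$, using the backward flow. The dipoles lie in opposite half-planes, and the resulting modification of $\Triv$ is still inessential in $|u|<1$.

An orbit entering with label in $(-b,b]$ is now trapped by the first dipole, and the one with label $-b$ converges to the left saddle. An orbit with $h>b$ avoids the second dipole, and the first adds $\tau_+(h)$ to its twist. An orbit with $h<-b$ avoids the first dipole, and the second adds $\tau_-(h)$. By \eqref{mu} and \eqref{twist}, the total twist vanishes for $|h|>b$. Since the displacement vanishes for $|h|\ge1$, we conclude:
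\begin{equation}\label{matched}
\text{every orbit that passes through has $|h|>b$ and $\Delta(h)=0$.}
\end{equation}

\subsection{Removing closed characteristics from the plug}

\begin{proof}[Proof of Proposition~\ref{plug} and Addendum~\ref{create}]
The planar field just constructed has finitely many zeros. By Lemma~\ref{dipole}(a,b), its periodic orbits form two smooth families, one in each island. They are parametrized by the labels strictly between that of the center and the nearer end of the corresponding interval $I_\pm$. Let $\Delta_\circ(h)$ be the change in $\theta$ around such an orbit.

We first arrange that $\Delta_\circ$ is nowhere zero. At a center it tends to a nonzero multiple of $C(H)$, by \eqref{Hflow}. At the other end of the family it tends to infinity, by Lemma~\ref{dipole}(c). Thus, its zeros lie in the interior of a compact interval $J_0$ of labels. Choose a copy of $\Rad$ over a rectangle in this family, with a slightly larger label interval $J_1$.

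For $e\in\R^2$, let $\sigma(h)$ be $\langle e,R(h)\rangle$ times a fixed cutoff that is 1 on $J_0$ and supported in the interior of $J_1$. The function $E=\sigma R-\sigma'C$ equals $e$ on $J_0$, and $E'=-(\sigma+\sigma'')C$. Subtract $E(h)\psi_0(m)\,dm$ from $\omega$ over the rectangle, where $\psi_0$ is a bump function of integral 1. For small $e$, this is a homotopy through radial structures. It preserves the planar orbits and adds $E$ to $\Delta_\circ$. We can choose $e$ arbitrarily small with $-e\notin\Delta_\circ(J_0)$, after which $\Delta_\circ$ has no zeros. Statement \eqref{matched} is unaffected.

Transfer the modification to the standard model by \eqref{subst}. It is supported where $|y|<\tan1<2$, and traps all orbits entering with $|y|\le\frac14$. Apply $g_0=T_{0,y_0,0}\circ S_{a,c}$, with $ac=r/2$ and $c$ small. The entire homotopy is then supported in the interior of the rectangle defining $\Pi$, and the trapped interval contains $|y-y_0|\le r/8$. Dividing by $\Gamma$ gives a structure satisfying (b). Over the center of an island, the characteristics have direction $\pm C(9\pi/2)=\pm\partial_z$, which $g_0$ preserves. This proves the addendum.

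The support condition and (b) persist if we replace $g_0$ by any nearby $g\in{\rm GL}(2,\R)$. A closed characteristic in $\Pi$ lies over a zero or a periodic orbit of the planar field. Hence, if there is one, then $g^{-1}l$ lies in a certain set $\Sigma\subset\R^2$ for some nonzero $l\in\Q\Gamma$. Here $\Sigma$ is the union of finitely many lines, given by the characteristic directions over the zeros, and the two curves $\Delta_\circ$. This set has measure zero, and $g\mapsto g^{-1}l$ is a submersion for each of the countably many $l$. Thus, (a) holds for almost every $g$.
\end{proof}

\section{Making room for the plug}\label{Room}

The hypersurface $w=0$ in $\Pi$ is fibered by tori that are tangent to its line field $\L$. These are the Legendrian tori that we must create. We seek them in the form (closed curve)$\times$($z$-circle).

Call a 1-form $\lambda$ on $xyw$-space {\em admissible} if $d\lambda$ is nowhere zero and $\beta_0\wedge d\lambda=0$. By \eqref{crit},
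$$\D_\lambda=\ker(dz-\lambda)\cap\ker\beta_0$$
is then a $z$-invariant Engel structure. Its characteristics project to the orbits of the line field $V=\ker d\lambda$, which lies in the contact structure $\ker\beta_0$. The standard model has $\lambda=y\,dx$ and $V$ spanned by $\partial_w$.

We need closed $\beta_0$-Legendrian curves transverse to $V$. The standard model has none, since $x$ would be monotonic along them. Let
$$\mathcal B=\{|x|<4,\ |y|<3,\ |w|<10\},\qquad \Omega=\{|x|<1,\ |y|<\tfrac1{20},\ w=0\}.$$

\begin{prop}\label{tori}
For each $\epsilon>0$ there is an admissible form $\lambda$ such that:
\begin{itemize}
\item[a)] It is joined to $y\,dx$ by a path of admissible forms, constant outside a compact subset of $\mathcal B$.
\item[b)] Each characteristic of $\D_\lambda$ is a graph over the $w$-axis, along which $x,y,z$ vary by less than $\epsilon$.
\item[c)] There is a compact annulus $\mathcal A\subset\mathcal B$, embedded transversely to $V$ and fibered by $\beta_0$-Legendrian circles, whose middle tenth contains $\Omega$.
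\end{itemize}
\end{prop}

\noindent The {\em middle tenth} is the union of fibers that remains after removing $9/20$ of the $|d\lambda|$-area from each side. It is essential that $\Omega$ does not depend on $\epsilon$.

\subsection{Wells}\label{Wells}
Put $Y=wx-y$, so that $dY-x\,dw=-\beta_0$. For a compactly supported function $U(w,Y,x)$, let
$$\lambda=y\,dx+U\,dw+U_x\,(dY-x\,dw),\qquad \Lambda=\tfrac12x^2+U,$$
with partial derivatives taken in the coordinates $(w,Y,x)$. Then
$$d\lambda=(d\Lambda_x-\Lambda_Y\,dw)\wedge(dY-x\,dw).$$
If $\Lambda_{xx}>0$, then $\lambda$ is admissible. Moreover, $V$ is transverse to the planes of constant $w$, and its orbits solve the Euler--Lagrange equations
$$\frac{dY}{dw}=x,\qquad \frac{d\Lambda_x}{dw}=\Lambda_Y.$$
The functions $sU$, $0\le s\le1$, give a path of admissible forms starting at $y\,dx$.

Let $\chi_0$ be a cutoff supported in $(-1,1)$ and equal to 1 on $[-\frac12,\frac12]$. Fix
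$$U=-8\pi^2Y^2\,\chi_0(Y/\eta)\,\chi_0(x)\,\chi_0(w),$$
with $0<\eta<1$ small enough that $\Lambda_{xx}>0$. We call this modification a {\em well}. It is supported where $|w|<1$, over the rectangle $|x|<1$, $|y|<2$, which we call its {\em shadow}. Orbits of $V$ over the shadow remain over it. The line $x=y=0$ is an orbit. Near it, for $|w|\le\frac12$, the equations reduce to the harmonic oscillator $Y''=-(4\pi)^2Y$.

Let $\varpi\colon\R^3\to\R^2$ send a point to the $xy$-coordinates of its $V$-orbit for large $w$. The contact planes project to oriented lines. Let $\varphi\colon\R^3\to\R$ be their angle, normalized to equal $\arctan w$ for large $w$. The contact condition says that $\varphi$ has positive derivative along each orbit, so $(\varpi,\varphi)$ is an open embedding in $\R^2\times\R$.

On the central orbit, the oscillator makes $\varphi$ increase by $4\pi$ between $w=-\frac12$ and $w=\frac12$. Also $\varphi=\pi/4$ at $w=1$. Hence there is a constant $d>0$ with this property: over each point of the segment $[-2d,2d]\times\{0\}$, the values of $\varphi$ for $|w|\le1$ include $[-2\pi,0]$.

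We will use copies of this well under $T_{x_0,y_0,0}\circ S_{a,c}$. Such a copy is supported in $|w|<c$, and has shadow $|x-x_0|<a$, $|y-y_0|<2ac$. The scaling preserves horizontal directions. Thus, the angles in $[-2\pi,0]$ are attained over the horizontal segment of radius $2da$ about $(x_0,y_0)$. For bounded $y_0$ and $a,c\le1$, the coordinates $x,y,z$ vary by $O(a)$ along any characteristic, since their variation in the original well is bounded.

\subsection{Zig-zags: proof of Proposition~\ref{tori}}
For a large integer $n$, set $a=6/(nd)<1$. Choose $c<1$ so small that $5c\le d$ and $5nac<\frac12$. Let
$$P_j=(3-jda,\ -2+5jac),\qquad j=0,\dots,n,$$
and place copies of the well at $P_0,\dots,P_{n-1}$. Their shadows are disjoint and lie in $-3<y<-\frac32$. Each characteristic meets at most one well, so (a) and (b) hold for large $n$.

Define $\varpi$ and $\varphi$ for the resulting form as before, and let $I(P)$ be the open interval of values of $\varphi$ on $\varpi^{-1}(P)\cap\mathcal B$. Call an immersed plane curve {\em liftable} if it has a continuous choice of tangent angle lying in $I(P)$ at each of its points $P$. Via $(\varpi,\varphi)$, such a curve lifts to a Legendrian curve in $\mathcal B$ transverse to $V$. Liftability is a $C^1$-open condition.

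We first observe that a corner between liftable arcs at $P$ can be rounded, in any neighborhood of $P$, whenever $I(P)$ has length greater than $\pi$. Choose a compact interval $I'\subset I(P)$ of length greater than $\pi$, whose interior contains both angles at the corner. Then $I'\subset I(P')$ for all $P'$ near $P$. Cut a small length $\delta$ from each arc. Join the two angle functions by one with values in $I'$ that passes through three fixed directions positively spanning $\R^2$. Choose a positive speed function with integral $O(\delta)$ that matches the speeds at the ends. The resulting arc misses the required endpoint by $O(\delta)$. Correct this by adding nonnegative bump functions, with integrals $O(\delta)$, to the speed near those three directions.

Now draw a zig-zag from $P_0$ to $P_n$. From $P_j$, travel horizontally to the left for a distance $da+5ac\le2da$, with angle $-\pi$. This segment is liftable by Section~\ref{Wells}. Then travel with angle $\pi/4$ to $P_{j+1}$. This segment lifts to the level $w=1$, above all of the wells.

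To return from $P_n$ to $P_0$, choose a function $k\colon[-3,3]\to[-2,0]$ whose graph joins these points, such that
\begin{itemize}
\item $k'=1$ near $-3$, and $k=0$ on a neighborhood of $[-2,2]$;
\item $|k'|<10$ everywhere, and $|k'|\ge1$ wherever $k\le-1$.
\end{itemize}
The Legendrian arc $y=k(x)$, $w=k'(x)$ avoids the supports of the wells, so it is transverse to $V$. Its image under $\varpi$ is a liftable arc that agrees with the graph of $k$ outside the shadows. It begins by smoothly continuing the zig-zag at $P_n$, and it ends at $P_0$ since the central orbit of a well is vertical.

Every corner of this closed curve occurs at a point $P$ with $I(P)\supset[-2\pi,0]$. Round the corners, and perturb the curve so that its only self-intersections are transverse double points. The result is a liftable closed curve that meets a neighborhood of the rectangle $|x|\le2$, $|y|\le1$ only along the $x$-axis. The two branches at each double point have different angles, so they lift to different points of the same $V$-orbit. Thus, the lift is embedded.

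For small $\delta>0$, the parallel curves at signed distances $s\delta$, $|s|\le1$, lift to an embedded annulus fibered by Legendrian circles. It is transverse to $V$ because $\varpi$ immerses it. We now widen it over the rectangle. Choose $\sigma\colon\R\to[0,1]$, supported in $(-2,2)$ and equal to 1 on $[-1,1]$, with $|\sigma'|\le2$. Over $|x|\le2$, replace the segment $y=s\delta$ by the graph
$$y=s\bigl(\delta+(1-\delta)\sigma(x)\bigr).$$
These graphs are disjoint and liftable, and they avoid the rest of the projected annulus. We obtain an embedded annulus $\mathcal A$ whose part $|s|<\frac1{20}$ contains $\Omega$.

The form $d\lambda$ is closed and annihilates $V$, so it equals $\varpi^*(dy\wedge dx)$. Hence the area between the fibers $0$ and $s$ is $|s|\int\sigma\,dx+O(\delta)$. For small $\delta$, the middle tenth of $\mathcal A$ therefore contains the part $|s|\le\frac1{20}$. This proves (c). \qed

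\subsection{Inserting the plug}

\begin{lem}\label{fit}
Let $\lambda$ and $\mathcal A$ be as in Proposition~\ref{tori}, and let $z$ range over $\R/\ell\Z$. Then there is an Engel embedding of a box $\Pi$ with $\Gamma=\Z\times\ell\Z$ into any neighborhood of $\mathcal A\times\R/\ell\Z$. It sends $\{w=0\}$ onto this hypersurface, preserving $z$-circles, with $|y-y_0|\le r/10$ corresponding to the middle tenth.
\end{lem}

\begin{proof}
Let $\tilde y$ be the function on $\mathcal A$ obtained by integrating $\lambda$ around each fiber. Since $d\lambda|\mathcal A$ is an area form, there is a function $\tilde x$ with values in $\R/\Z$ such that $(\tilde x,\tilde y)$ are coordinates and $d\lambda=d\tilde y\wedge d\tilde x$. (These are action-angle coordinates.) The form $\lambda-\tilde y\,d\tilde x$ is closed with zero period, so it equals $dS$ for some function $S$. With $\tilde z=z-S$, the hypersurface has $\xi=\ker(d\tilde z-\tilde y\,d\tilde x)$. Since the fibers are Legendrian, $\L=\xi\cap\ker d\tilde y$. Now apply Section~\ref{Develop}, letting $[y_0-r,y_0+r]$ be the range of $\tilde y$.
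\end{proof}

\section{Destroying and prescribing closed characteristics}\label{Proofs}

\begin{proof}[Proof of Theorem~\ref{relative}]
Let $\D$ be the given structure, and let $O$ be an isolating neighborhood of $K$. Apply Lemma~\ref{cover} to $K$ and the closure of $M-O$. We obtain finitely many model solid tori whose inner parts meet every characteristic not in $K$. For small $\delta$, their closed thickenings $|w|\le\delta$ are standard, mutually disjoint, and disjoint from $K$. Let $Q$ be the union of these thickenings.

First we place disjoint copies of $\mathcal B$ in each thickening, so that the corresponding copies of $\Omega$ project over the whole inner square $|x|,|y|<r$. By Weyl's Theorem \cite{We}, for every $(s,t)\in\R^2/\Z^2$ the sequence $s+kt+k^2\sqrt2$, $k\ge0$, is dense mod 1. By compactness, there is a $k_0$ such that for every $(s,t)$, some term with $k\le k_0$ lies at distance less than $1/120$ from an integer.

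For $0\le k\le k_0$ and $j\in\Z$, put $y_{jk}=6rc(j-k^2\sqrt2)$. The map $T_{0,y_{jk},20kc}\circ S_{r,c}$ sends $\mathcal B$ to
$$\{|x|<4r,\ |y-20kcx-y_{jk}|<3rc,\ |w-20kc|<10c\}.$$
These boxes are pairwise disjoint. The image of $\Omega$ projects to
$$\{|x|<r,\ |y-20kcx-y_{jk}|<rc/20\}.$$
Taking $s=y/(6rc)$ and $t=-20x/(6r)$ shows that these projections cover the inner square. Keep only the finitely many boxes for which the projection meets that square. Since $k_0$ is independent of $c$, they all lie in the interior of the thickening when $c$ is small. Fix such a $c$, and call the product of each retained copy of $\Omega$ with the $z$-circle a {\em window}. The windows are open pieces of hypersurfaces of constant $w$, and every $\D$-characteristic not in $K$ crosses one.

Apply Proposition~\ref{tori} in every box. This gives an Engel structure $\D^\epsilon$, homotopic to $\D$ with support in the interior of $Q$. We claim that for small $\epsilon$, every $\D^\epsilon$-characteristic meeting $Q$ crosses a window.

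Choose a vector field $W$ spanning $\W$ that equals $\pm\partial_w$ on each component of $Q$. Let $W^\epsilon$ be the characteristic field of $\D^\epsilon$ that equals $W$ outside $Q$ and has $dw(W^\epsilon)=dw(W)$ on $Q$. By Proposition~\ref{tori}(b), an orbit of $W^\epsilon$ crossing $Q$ stays within $O(\epsilon)$ of the corresponding orbit of $W$. Each complete crossing takes time $2\delta$, so there are boundedly many in bounded time. Thus, the flows of $W^\epsilon$ converge to that of $W$, uniformly on compact time intervals.

If the claim fails, there are $\epsilon_i\to0$ and points $P_i\in Q$ whose $W^{\epsilon_i}$-orbits miss all windows. We may assume $P_i\to P\in Q$. Since $P\notin K$, its $W$-orbit crosses a window. The orbits of $P_i$ converge to it, and near that window they are graphs over $w$. Hence they also cross the window for large $i$. This contradiction proves the claim.

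Fix such an $\epsilon$. A $\D^\epsilon$-characteristic that misses all windows now avoids $Q$. It is therefore a $\D$-characteristic missing all windows, and so lies in $K$.

By Lemma~\ref{fit}, there are disjoint boxes $\Pi$ in $Q$, one around each window, with the window contained in $\{w=0,\ |y-y_0|\le r/10\}$. Apply Proposition~\ref{plug} in each, and consider a closed characteristic of the resulting structure. By Proposition~\ref{plug}(a), it is not contained in a plug. By (b), replacing each of its passages through a plug with a segment parallel to the $w$-axis gives a closed $\D^\epsilon$-characteristic that misses all windows. The latter lies in $K$. In particular, there were no such passages, and the original characteristic lies in $K$. All of our homotopies were supported in $Q$, so they are constant near $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{prescribe}]
Represent the given classes by disjoint embedded loops. Generically these are nowhere tangent to $\W$, so they lie in disjoint $\W$-transverse hypersurfaces. In the latter, they are isotopic to transverse knots (e.g.\ \cite[Proposition~2.1]{Go}). Thus, the classes are represented by the cores of disjoint model solid tori. In a thickening of each, place one small copy of $\mathcal B$ and apply Proposition~\ref{tori}, Lemma~\ref{fit} and Addendum~\ref{create}. After this homotopy, there are $n$ distinct closed characteristics representing $c_1,\dots,c_n$.

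Next we make each of these hyperbolic. Choose a small flow box $N\times[0,1]$ that it crosses once and that the others avoid. Choose Darboux coordinates on $N$ centered at the crossing point, with contact form $\alpha_0$. Replace $\E$ in the box by $\ker(\alpha_0-G_t\,dt)$, where $G_t$ is a compactly supported contact Hamiltonian vanishing for $t$ near 0 and 1. We take its time-one map to equal $(x,y,z)\mapsto(sx,sy,s^2z)$ near the origin. For $s$ near 1, this change is $C^\infty$-small. The new characteristic line field, together with the old line field $\L$ on the slices, therefore spans an Engel structure, and varying $s$ gives a homotopy.

The linearized return map preserves $\xi$. The perturbation multiplies its two eigenvalues on $\xi$ by $s$, and its third eigenvalue by $s^2$. It is thus hyperbolic for all $s\ne1$ sufficiently close to 1. The union of the $n$ closed characteristics is now isolated, and Theorem~\ref{relative} removes all of the others.
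\end{proof}

\end{document}
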